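\documentclass[11pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\odd}{{\rm odd}}
\newcommand{\w}{\widehat}
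\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\title[Recognition of rational homogeneous spaces]{Fundamental forms and the recognition of rational homogeneous spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a Fano manifold of Picard number 1 is biregular to $F_4/P_3$, or to $F_4/P_4$, if it has the same variety of minimal rational tangents at a general point. These are the two cases left open by the work of Mok, Hong--Hwang and Hwang--Li. It follows that every rational homogeneous space of Picard number 1 is recognized by its variety of minimal rational tangents. The proof shows that there are only two possible local geometries, and that one of them cannot occur on a Fano manifold of Picard number 1.
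\end{abstract}

\maketitle

\medskip
MSC2020: 14J45, 14M17, 53A20, 53C10

\section{Introduction}
All varieties and Lie algebras are complex, and all maps and sections are holomorphic. The space of lines through the origin of a vector space $V$ is $\BP V$, and $\w Z\subset V$ is the cone over $Z\subset \BP V$. Simple roots are numbered as in Bourbaki.

We begin with the basic notion of the theory of Hwang and Mok \cite{HM99}.

\begin{definition}\label{d.vmrt}
Let $X$ be a projective manifold.
\begin{itemize}
\item[(i)] A {\em family of minimal rational curves} is an irreducible component $\sK$ of the space of rational curves on $X$ whose members through a general point form a nonempty projective family.
\item[(ii)] For general $x\in X$, the closure $\sC_x\subset \BP T_xX$ of the set of tangent directions of members through $x$ is the {\em variety of minimal rational tangents} (VMRT) at $x$. The closure $\sC\subset \BP TX$ of their union is the {\em VMRT-structure}.
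\item[(iii)] Let $Y$ be a Fano manifold of Picard number 1 with a family of minimal rational curves. We say that $Y$ is {\em recognized by its VMRT} if the following holds. Whenever $X$ is a Fano manifold of Picard number 1 with a family of minimal rational curves, and $\sC_x\subset\BP T_xX$ is projectively equivalent to the VMRT of $Y$ at a general point for general $x\in X$, then $X$ is biregular to $Y$.
\end{itemize}
\end{definition}

On a rational homogeneous space of Picard number 1, the minimal rational curves are the lines. The {\em recognition problem} asks whether all these spaces are recognized by their VMRT. The following is due to Mok \cite{Mo08} and Hong--Hwang \cite{HH08} for long roots, and to Hwang--Li \cite{HL21} for symplectic Grassmannians.

\begin{theorem}\label{t.known}
A rational homogeneous space of Picard number 1, other than $F_4/P_3$ and $F_4/P_4$, is recognized by its VMRT.
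\end{theorem}

The two exceptions, of dimensions 20 and 15, are posed as a question in the introduction of \cite{HL21}. Our main result answers it.

\begin{theorem}\label{t.main}
The spaces $F_4/P_3$ and $F_4/P_4$ are recognized by their VMRT. Consequently, so is every rational homogeneous space of Picard number 1.
\end{theorem}

Let $Y$ be one of these two spaces. Let $Z\subset \BP T_oY$ be its VMRT at a base point and let $V\subset T_oY$ be the span of $\w Z$. The Frobenius bracket of the invariant distribution defined by $V$ makes $\fm=V\oplus (T_oY/V)$ a graded nilpotent Lie algebra; for $F_4/P_4$ we have $V=T_oY$ and $\fm$ is abelian. The left translates of $Z\subset\BP\fm$ form a subbundle of $\BP T(\exp\fm)$, which we call the {\em flat model}. The proof of Theorem \ref{t.main} has two parts. The first makes no assumption on the Picard number.

\begin{theorem}\label{t.local}
Let $X$ be a projective manifold with a family of minimal rational curves whose VMRT at a general point is projectively equivalent to $Z\subset \BP T_oY$. If $Y=F_4/P_3$, assume that the distribution spanned by the VMRT's is bracket-generating. Then a general point of $X$ has a neighborhood with an open embedding into $Y$ or into $\exp\fm$, whose differential carries $\sC$ to the VMRT-structure of $Y$ or to the flat model, respectively.
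\end{theorem}

The second part is global.

\begin{theorem}\label{t.flat}
In Theorem \ref{t.local}, the flat model does not occur when $X$ is a Fano manifold of Picard number 1.
\end{theorem}

To combine them, we use the Cartan--Fubini extension theorem \cite[Theorem 1.2]{HM01}.

\begin{theorem}\label{t.CF}
Let $X$ and $X'$ be Fano manifolds of Picard number 1 with families of minimal rational curves. Assume that the VMRT of $X$ at a general point is smooth, irreducible and not linear. Then a biholomorphic map between connected open subsets of $X$ and $X'$ that preserves the VMRT-structures extends to an isomorphism $X\cong X'$.
\end{theorem}

On a Fano manifold of Picard number 1, no proper integrable distribution contains the VMRT's \cite[Proposition 1.2.2]{HM99}. So the bracket-generating condition holds, and Theorem \ref{t.main} follows from Theorems \ref{t.local}, \ref{t.flat}, \ref{t.CF} and \ref{t.known}. It also completes a larger classification.

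\begin{corollary}\label{c.horo}
Every smooth projective horospherical variety of Picard number 1, homogeneous or not, is recognized by its VMRT.
\end{corollary}

\begin{proof}
The nonhomogeneous ones are classified in \cite{Pa09}, and their recognition is proved in \cite{HL21}, \cite{HL24} and \cite{HK25}. The homogeneous ones are covered by Theorem \ref{t.main}.
\end{proof}

Occhetta, Sol\'a Conde and Watanabe \cite{OSW} characterized $F_4/P_4$ under hypotheses on the rational curves through every point. To our recollection, a treatment of $F_4/P_4$ has also been announced by Hwang, Li and Timashev; we have not seen it and claim no priority over it. We know of no earlier recognition theorem for $F_4/P_3$.

Our starting point is the specialization theorem for Euler-symmetric varieties in \cite{HL26}, which was designed with the recognition problem in view. Together with the transport of fundamental forms along rational curves from \cite{Mo08}, \cite{HH08} and \cite{HK25}, it extends the geometric structure along a whole minimal rational curve. The idea of killing curvature by restricting it to such curves comes from \cite{HM97}, \cite{HH08} and \cite{HL21}. The flat model plays the role that presymplectic Grassmannians play in \cite{HL21}.

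The difficulty pointed out in \cite{HL21} is the computation of a non-reductive prolongation algebra and of the associated Spencer complexes. We compute neither. Two trace arguments (Propositions \ref{p.prolong} and \ref{p.vanish}) show that a single scalar invariant survives. If it is nonzero, we obtain $Y$. If it is zero, we obtain the flat model, and with it an action of ${\rm Spin}_9\times\C^*$ on $X$. We exclude this action by comparing weights at its source and sink, in the spirit of \cite{RW22}.

Section \ref{s.model} describes $Z$ and its symmetries. Section \ref{s.curves} studies the VMRT along minimal rational curves, and Section \ref{s.gauge} gives a criterion for flatness. Theorems \ref{t.local} and \ref{t.flat} are proved in Sections \ref{s.local} and \ref{s.flat}.

\section{Infinitesimal symmetries of the minimal rational tangents}\label{s.model}

\begin{notation}\label{n.f}
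Let $\ff$ be the simple Lie algebra with roots $\pm\ep_i$, $\pm\ep_i\pm\ep_j$ and $\frac12(\pm\ep_1\pm\ep_2\pm\ep_3\pm\ep_4)$, and let $F$ be its adjoint group. Weights and elements of the Cartan subalgebra are written in these coordinates. Put
$$E=(2,2,2,0)\ \mbox{ in case (a)},\qquad E=(2,0,0,0)\ \mbox{ in case (b)}.$$
Let $\ff_i$ be the $i$-eigenspace of ${\rm ad}\,E$. Let $F_0\subset P\subset F$ be the connected subgroups with Lie algebras $\ff_0$ and $\fp=\oplus_{i\ge0}\ff_i$. Then $Y=F/P$ is $F_4/P_3$ in case (a) and $F_4/P_4$ in case (b). We identify $T_oY=\ff/\fp$ with $\ff_-=\oplus_{i<0}\ff_i$.
\begin{itemize}
\item[(a)] Here $[\ff_0,\ff_0]=\fsl(U)\oplus\fsl(Q)$ with $\dim U=3$, $\dim Q=2$, and
$$\ff_{-1}=U^*\otimes Q,\quad \ff_{-2}=U\otimes\Sym^2Q,\quad \ff_{-3}=Q,\quad\ff_{-4}=\wedge^2U.$$
Identify $\Sym^2Q$ with $\fsl(Q)$, which has an invariant form $(\,,)$. After scaling,
$$[e\otimes q,u\otimes r]=e(u)\,r(q),\qquad [u\otimes r,u'\otimes r']=(r,r')\,u\wedge u'.$$
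\item[(b)] Here $[\ff_0,\ff_0]=\mathfrak{so}_7$ and $\ff_-=\ff_{-1}\oplus\ff_{-2}$, where $\ff_{-1}$ is the spin module and $\ff_{-2}$ is the vector module.
\end{itemize}
\end{notation}

We recall the description of $Z$ from \cite[Sections 4 and 6]{LM03}, \cite{HM04} and \cite{HM05}. Let $Z_i\subset\BP\ff_{-i}$, $i=1,2$, be the closed $F_0$-orbit. For $0\ne y\in\w Z_2$ put $I_y=[\ff_1,y]\subset\ff_{-1}$. The variety $Z$ is smooth and irreducible, and it spans $V=\ff_{-1}\oplus\ff_{-2}$. It is the union of the closed $P$-orbit $Z_1$ and the open $P$-orbit
$$Z\setminus Z_1=\{[x+y]\mid 0\neq y\in\w Z_2,\ x\in I_y\}.$$
Put $p=\dim Z$. In case (a),
$$\w Z=\{e\otimes q+u\otimes q^2\mid e(u)=0\},\qquad p=5,\qquad\dim Z_1=3.$$
In case (b), $Z$ is a smooth hyperplane section of the spinor tenfold, $p=9$, $\dim Z_1=6$, and $I_y$ is the kernel of Clifford multiplication by $y$.

Let $A$ be the endomorphism of $\ff$ equal to $0$ on $\ff^{\ev}=\oplus\ff_{2i}$ and to $1$ on $\ff^{\odd}=\oplus\ff_{2i+1}$. In both cases $\ff^{\ev}\cong\mathfrak{so}_9$ has the roots $\pm\ep_i$, $\pm\ep_i\pm\ep_j$.

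\begin{lemma}\label{l.aut}
The group $G_0=\{g\in\GL(V)\mid g\w Z=\w Z\}$ is generated by $F_0$, $\exp\ff_1$ and the elements $t^A$, $t\in\C^*$. Thus it is connected, with Lie algebra $\fg_0=\ff_0\oplus\ff_1\oplus\C A$.
\end{lemma}

\begin{proof}
The listed elements preserve $\w Z$. The identity component of $G_0$ is not transitive on $Z$. In case (b), $Z$ is the nonhomogeneous variety $(B_3,\alpha_1,\alpha_3)$ of \cite{Pa09}. In case (a), $Z$ is fibered over $\BP Q$ in quadrics spanning 6-dimensional subspaces. Transitivity would force $Z\cong\BP^1\times{\mathbb Q}^4$ and make $\dim V=15$ divisible by $6$.

Hence any $g\in G_0$ preserves $Z_1$ and $\ff_{-1}$, and induces an automorphism of $\w Z_2\subset V/\ff_{-1}$. As $Z_2$ is $\BP^2\times\BP^1$ or ${\mathbb Q}^5$, all such automorphisms come from $F_0$. So we may assume that $g$ is trivial on $V/\ff_{-1}$. Then $g$ preserves each $I_y$. Every point of $Z_1$ is an intersection of subspaces $\BP I_y$. This is clear in case (a), where $I_{u\otimes q^2}=u^\perp\otimes q$. In case (b), let $y$ run through the maximal isotropic subspace attached to a pure spinor. Thus $g$ fixes $Z_1$ pointwise and is scalar on $\ff_{-1}$.

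After multiplying by some $t^A$, we have $g=1+b$, where $b\in\Hom(\ff_{-2},\ff_{-1})$ and $b(y)\in I_y$ for all $y$. Such maps $b$ are sections of the irreducible homogeneous bundle on $Z_2$ with fiber $\Hom(\C y,I_y)$. By the Borel--Weil theorem, the space of sections is irreducible. It contains $\ff_1$, so $b\in\ff_1$.
\end{proof}

\begin{notation}\label{n.h}
Let $\beta=-\ep_1-\ep_4$ in case (a) and $\beta=-\ep_1-\ep_2$ in case (b). Let $\alpha\in\ff_{-2}$ be a root vector for $\beta$, and let $h$ be the coroot of $\beta$. Then $z=[\alpha]$ lies in the open orbit of $Z$. Put $W=T_zZ$.

All modules are finite-dimensional and algebraic. For a $G_0$-module $M$, let $M_{(j)}$ be the $j$-eigenspace of $h$ and let $M_{(\ge j)}=\oplus_{i\ge j}M_{(i)}$. The list of roots gives the following.
\begin{itemize}
\item[(i)] In case (a), $h$ has eigenvalues $2,1,0,-1$ on $V$, with multiplicities $1,5,6,3$. Its traces on $\ff_{-1}$ and $\ff_{-3}\oplus\ff_{-4}$ are $1$ and $3$. In case (b), its eigenvalues on $V$ are $2,1,0$, with multiplicities $1,9,5$.
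\item[(ii)] We have $h=-\kappa E+h'$, where $\kappa=\frac16$ or $\frac12$, and $h'\in[\ff_0,\ff_0]$ lies in no proper ideal of $[\ff_0,\ff_0]$.
\end{itemize}
\end{notation}

The $k$-th fundamental form of a germ of submanifold of $\BP V$ is the space $S^k$ of degree $k$ terms of the linear forms that vanish on it to order at least $k$. Let $S=\oplus S^k\subset\Sym W^*$ be the system of fundamental forms of $Z$ at $z$, and let $\Aut(S)\subset\GL(W)$ be its stabilizer. The {\em Euler-symmetric variety} $Z^S$ of \cite{FH20} is the closure of the image of
$$W\to\BP\big(\oplus_k\Sym^kW/(S^k)^\perp\big),\qquad w\mapsto\textstyle\sum_k[w^k].$$

\begin{lemma}\label{l.euler}
Let $H\subset G_0$ be the stabilizer of $z$.
\begin{itemize}
\item[(i)] $Z\subset\BP V$ is projectively equivalent to $Z^S$, and its affine osculating spaces at $z$ are the $V_{(\ge j)}$.
\item[(ii)] The homomorphism $H\to\GL(\C\alpha)\times\Aut(S)$ is surjective.
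\item[(iii)] For any $G_0$-module $M$, the group $H$ preserves each $M_{(\ge j)}$. If $g\in H$ acts by $t^2$ on $\C\alpha$ and by $t^{-1}$ on $W$, then it acts by $t^j$ on $M_{(\ge j)}/M_{(\ge j+1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $T_\alpha\w Z=[\fp,\alpha]$ modulo $\fp$. Since $\beta$ is long, any root whose sum with $\beta$ is a root takes the value $-1$ on $h$. So $T_\alpha\w Z\subset V_{(\ge1)}$, with equality by dimension. Near $z$, write $Z$ as a graph
$$\{[\alpha+w+\phi_2(w)+\phi_3(w)]\mid w\in V_{(1)}\},\qquad\phi_k(w)\in V_{(2-k)}.$$
Invariance under $t^h$ shows that $\phi_k$ is homogeneous of degree $k$. Its values span $V_{(2-k)}$, because $Z$ spans $V$. Thus $V_{(2-k)}\cong\C\alpha\otimes\Sym^kW/(S^k)^\perp$, which proves (i). Then (ii) holds because $\Aut(S)$ and the scalars act on $\w Z^S$.

An element $g\in H$ preserves the osculating spaces. Hence $\bar g=\lim_{s\to0}s^hgs^{-h}$ exists in $\GL(V)$, and so in $G_0$. It follows that $g$ preserves $M_{(\ge j)}$ and acts on the graded pieces as $\bar g$ does. By the description of $V_{(2-k)}$, the element $\bar g$ is determined by the action of $g$ on $\C\alpha$ and $W$. In the situation of (iii), this gives $\bar g=t^h$.
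\end{proof}

\begin{definition}\label{d.contraction}
Let $\ff'$ be the vector space $\ff$ with the bracket of any two odd elements replaced by $0$ and all other brackets unchanged. Then $A$ is a derivation of the Lie algebra $\ff'$. Grade $\ff'\rtimes\C A$ by the eigenvalues of $\frac12(E-A)$, so that $\ff_i$ has degree $\lfloor i/2\rfloor$. The part of degree $0$ is $\fg_0$, and the negative part is
$$\fm=\fm_{-1}\oplus\fm_{-2},\qquad\fm_{-1}=V,\quad\fm_{-2}=\ff_{-3}\oplus\ff_{-4}.$$
The group $G_0$ acts on $\fm$ by automorphisms. Let $\fg=\oplus\fg_k$ be the Tanaka prolongation of $(\fm,\fg_0)$. Its universal property gives a graded homomorphism $\ff'\rtimes\C A\to\fg$ that is the identity on $\fm\oplus\fg_0$.
\end{definition}

\begin{proposition}\label{p.prolong}
The Lie algebra $\fg$ is finite-dimensional. The eigenvalues of $A$ on $\fg$ are nonnegative integers, and $E$ acts on $\fg_k$ as $2k+A$.
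\end{proposition}

\begin{proof}
As $Z\subsetneq\BP V$ is smooth, irreducible and nondegenerate, the second prolongation of $\fg_0\subset\mathfrak{gl}(V)$ vanishes \cite[Theorem 1.1.2]{HM05}. The prolongation of $(\fm,\fg_0)$ is finite-dimensional whenever $\fg_0\subset\mathfrak{gl}(\fm_{-1})$ is of finite type \cite[Theorem 11.1 and its corollaries]{Ta70}. So $\dim\fg<\infty$. The formula for $E$ holds because $\frac12(E-A)$ is the grading element.

The element $A$ is semisimple with integer eigenvalues on $\fg$, and its eigenvalues on $\fm\oplus\fg_0$ are $0$ and $1$. So its $(-1)$-eigenspace lies in $\oplus_{k\ge1}\fg_k$, and $E$ has only positive eigenvalues on it. But this eigenspace is a module over the simple Lie algebra $\ff^{\ev}$, which contains $E$. Hence $E$ has trace zero on it, and it must vanish.

Finally, suppose that $\xi\in\fg_k$ is an eigenvector with eigenvalue $\le-2$, with $k$ minimal. Then $k\geq 1$, and $[\xi,\fm_{-1}]\subset\fg_{k-1}$ involves only negative eigenvalues. Thus $[\xi,\fm_{-1}]=0$ and $\xi=0$, a contradiction.
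\end{proof}

The next lemma determines the symbol algebra in case (a); compare \cite{HM04}.

\begin{lemma}\label{l.symbol}
In case (a), let $R\subset\wedge^2V$ be the span of all $v\wedge v'$ with $[v]\in Z\setminus Z_1$ and $v'\in T_v\w Z$.
\begin{itemize}
\item[(i)] Let $\varphi$ be a bilinear map on $\ff_{-1}\times\ff_{-3}$ with $\varphi(x,[x',y])=\varphi(x',[x,y])$ for all $x,x'\in\ff_{-1}$ and $y\in\ff_{-2}$. Then $\varphi=0$.
\item[(ii)] $\fm$ is the quotient of the free Lie algebra on $V$ by the ideal generated by $R$.
\item[(iii)] The kernel of ${\rm ad}\,\alpha:V\to\fm_{-2}$ has dimension $12$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take $x=e\otimes q$, $x'=e'\otimes q'$ and $y=u\otimes r$ with $e(u)=0$ and $e'(u)=1$. We get $\varphi(x,r(q'))=0$ for all $r$ and $q'$. Part (iii) is read off from Notation \ref{n.f}(a).

For (ii), note that $[\alpha,V_{(1)}]=0$ since $3$ is not an eigenvalue of $h$ on $\ff$. So the bracket of $\fm$ kills $R$. The tangent space at $e\otimes q+u\otimes q^2$ is spanned by the vectors
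$$e'\otimes q+u'\otimes q^2\ \mbox{ with }e'(u)+e(u')=0,\qquad e\otimes q'+2u\otimes qq'.$$
Since $R$ is $A$-stable, it contains the components of its generators in each summand of $\wedge^2V=\wedge^2\ff_{-1}\oplus(\ff_{-1}\otimes\ff_{-2})\oplus\wedge^2\ff_{-2}$. The two kinds of tangent vectors give the following.
\begin{itemize}
\item In $\wedge^2\ff_{-1}$, they give $\wedge^2U^*\otimes\Sym^2Q$ and $\Sym^2U^*\otimes\wedge^2Q$, which is everything.
\item In $\wedge^2\ff_{-2}$, they give $\wedge^2U\otimes\Sym^4Q$ and $\Sym^2U\otimes\wedge^2\Sym^2Q$. Only $\wedge^2U$ remains.
\item In $\ff_{-1}\otimes\ff_{-2}=(\fsl(U)\oplus\C)\otimes(\Sym^3Q\oplus Q)$, they give
$$(e\otimes u'-e'\otimes u)\otimes(q\otimes q^2)\quad\mbox{and}\quad (e\otimes u)\otimes(2q\otimes qq'-q'\otimes q^2).$$
The former span $(\fsl(U)\oplus\C)\otimes\Sym^3Q$. The latter have nonzero components in $\fsl(U)\otimes Q$. Only $Q$ remains.
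\end{itemize}
Thus $\wedge^2V/R=\fm_{-2}$. It remains to show that $[V,\fm_{-2}]=0$ in the quotient of the free Lie algebra.

The Jacobi identity and (i) give $[\ff_{-1},\ff_{-3}]=0$. For $x=e\otimes q$, $y=u\otimes r$ and $y'=u'\otimes r'$ with $e(u)=1$ and $e(u')=0$, the Jacobi identity reads
$$(r,r')\,[x,u\wedge u']=[r(q),y'].$$
Choosing $r$ invertible and orthogonal to $r'$ gives $[\ff_{-3},\ff_{-2}]=0$. Choosing $(r,r')\neq0$ then gives $[\ff_{-1},\ff_{-4}]=0$. Lastly, given $y''=u''\otimes r''$, choose $r$ with $(r,r'')=0$ and $(r,r)\ne0$. The Jacobi identity for $u\otimes r$, $u'\otimes r$, $y''$ gives $[y'',u\wedge u']=0$.
\end{proof}

\section{Fundamental forms along minimal rational curves}\label{s.curves}

We shall use the following result \cite[Corollary 1.7]{HL26}.

\begin{theorem}\label{t.limit}
Let $\Delta$ be the unit disc and let ${\mathcal Z}\subset\Delta\times\BP V$ be an irreducible closed analytic set whose fibers over $\Delta\setminus\{0\}$ are projectively equivalent to $Z^S$. Suppose that some irreducible component of the central fiber has fundamental forms equivalent to $S$ at its general point. Then the central fiber, as a set, is projectively equivalent to $Z^S$.
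\end{theorem}

\begin{notation}\label{n.curves}
Let $X$ and $\sK$ be as in Theorem \ref{t.local}. The VMRT's span a distribution $D$, which is a subbundle of $TX$ on a Zariski open set $X_1$ with complement of codimension at least $2$. In case (b), $D=TX$. We recall some standard facts (see \cite[Section 1]{HM99} and \cite[Section 2]{Mo08}).
\begin{itemize}
\item[(i)] A general member $\gamma:\BP^1\to X$ of $\sK$ avoids any given subvariety of codimension at least $2$. It is {\em standard}, that is, $\gamma^*TX=T^+\oplus\sO^{\oplus(\dim X-p-1)}$, where $T^+=\sO(2)\oplus\sO(1)^{\oplus p}$ and $\sO(2)=T\BP^1$.
\item[(ii)] Let $\sU$ be the universal family of standard members. The evaluation $\mu:\sU\to X$ is smooth, and the tangent map $\tau:\sU\to\sC$ is dominant and is an immersion on each fiber of $\mu$. For $u\in\sU$, let $Z_u\subset\BP T_{\mu(u)}X$ be the image of the germ of this fiber at $u$.
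\item[(iii)] Along a standard member, the affine tangent spaces of the $Z_u$ form the bundle $T^+$. Their tangent spaces form $T^\mu=\Hom(T\BP^1,T^+/T\BP^1)\cong\sO(-1)^{\oplus p}$.
\end{itemize}
\end{notation}

\begin{lemma}\label{l.bracket}
\begin{itemize}
\item[(i)] Let $\gamma$ be a standard member contained in $X_1$. The Frobenius bracket $\wedge^2D\to TX/D$ kills $\dot\gamma\wedge\sigma$ for every $\sigma\in H^0(\BP^1,\gamma^*D)$.
\item[(ii)] For general $x\in X$, every isomorphism $V\to D_x$ carrying $Z$ to $\sC_x$ extends to an isomorphism of $\fm$ with the symbol algebra of $D$ at $x$.
\end{itemize}
\end{lemma}

\begin{proof}
As $\gamma$ is free, $\sigma$ is the derivative of a deformation $\gamma_s(t)$, and all $\gamma_s$ are tangent to $D$. For a local 1-form $\vartheta$ annihilating $D$, we get
$$d\vartheta(\dot\gamma,\sigma)=\p_t\big(\vartheta(\sigma)\big)-\p_s\big(\vartheta(\dot\gamma_s)\big)=0,$$
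proving (i). Part (ii) is trivial in case (b). In case (a), $T^+$ is globally generated, so the Frobenius bracket kills $R$. By Lemma \ref{l.symbol}, the symbol algebra is a quotient of $\fm$. As $D$ is bracket-generating, both have dimension $20$.
\end{proof}

Let $X_2\subset X_1$ be a dense Zariski open set over which $\sC$ is a smooth family with fibers equivalent to $Z$ and Lemma \ref{l.bracket}(ii) holds. Let $\sK^o$ be the Zariski open set of standard members that lie in $X_1$ and are tangent to the open orbit of $\sC_x$ at some $x\in X_2$. Let $\sU^o$ be its universal family. The proof of the next lemma follows \cite{Mo08} and \cite[Section 2]{HK25}.

\begin{lemma}\label{l.constant}
Along each member $\gamma$ of $\sK^o$, there is an isomorphism $T^\mu\cong W\otimes\sO(-1)$ that identifies the fundamental forms of $Z_u$ with $S$ at every point $u$ of $\gamma$.
\end{lemma}

\begin{proof}
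Write $T^\mu=W\otimes\sO(-1)$. The fundamental forms are equivalent to $S$ at a general point of $\gamma$, so it suffices to show that they are constant. The second fundamental forms give a homomorphism
$$\Sym^2T^\mu\otimes T\BP^1\to\gamma^*TX/T^+$$
between trivial bundles, which is therefore constant. The second osculating spaces form a subbundle $T^{(2)}\subset\gamma^*D$, isomorphic to the sum of $T^+$ and a trivial bundle, and $\gamma^*TX/T^{(2)}$ is trivial. In case (b), $T^{(2)}=\gamma^*TX$ and we are done.

In case (a), $T^{(2)}$ has rank $12$. The bundle ${\mathcal N}=\gamma^*D/T^{(2)}$ of rank $3$ is a subbundle of a trivial bundle. The third fundamental forms give a generically surjective homomorphism
$$\Sym^3T^\mu\otimes T\BP^1=\Sym^3W\otimes\sO(-1)\to{\mathcal N}.$$
So each summand of $\mathcal N$ has degree $0$ or $-1$. Suppose that one has degree $0$. Since $H^1(\BP^1,T^{(2)})=0$, the sections of $\gamma^*D$ then span a subspace of dimension at least $13$ in each fiber. This contradicts Lemmas \ref{l.bracket} and \ref{l.symbol}(iii). Hence ${\mathcal N}\cong\sO(-1)^{\oplus3}$, and the homomorphism is constant and everywhere surjective. As $Z_u\subset\BP D_{\mu(u)}$, all higher fundamental forms vanish.
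\end{proof}

For a principal bundle $\sP$ and a module $M$ over its group, let $\sP(M)$ be the associated vector bundle.

\begin{proposition}\label{p.extend}
There is a Zariski open set $X^o\subset X_1$, containing the general members of $\sK$, with the following properties.
\begin{itemize}
\item[(i)] The isomorphisms $V\to D_x$ carrying $Z$ to $\sC_x$ form a principal $G_0$-bundle $\sP$ on $X^o$. Each of them extends to an isomorphism of $\fm$ with the symbol algebra $D_x\oplus T_xX/D_x$.
\item[(ii)] Let $\gamma$ be a general member and $M$ a $G_0$-module. The frames in $\gamma^*\sP$ that send $z$ to $[\dot\gamma]$ carry the subspaces $M_{(\ge j)}$ to a filtration of $\gamma^*\sP(M)$ by subbundles. Its $j$-th graded piece is a direct sum of copies of $\sO(j)$.
\end{itemize}
\end{proposition}

\begin{proof}
The family $\sC|_{X_2}$ is a section of the relative Hilbert scheme of $\BP D$ over $X_2$. This section extends to the complement of a closed subset of codimension at least $2$. Let $X_3$ be the set of points where the extension is defined and its value is projectively equivalent to $Z$. It is Zariski open, because an orbit is open in its closure. The principal bundle $\sP$ is defined over $X_3$.

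We claim that a general member lies in $X_3$. Otherwise the members of $\sK^o$ meet a divisorial component of $X\setminus X_3$. As $\mu$ is smooth, a general point $x$ of this component lies in $\mu(\sU^o)$. Take a disc $\Delta$ centered at $x$ with $\Delta\setminus\{x\}\subset X_2$, and consider the flat family over $\Delta$ given by the extended section. Since $\mu$ is a submersion, its central fiber contains the $p$-dimensional set $\tau(\mu^{-1}(x)\cap\sU^o)$. By Lemma \ref{l.constant}, one component of the central fiber has fundamental forms $S$ at its general point. By Theorem \ref{t.limit} and Lemma \ref{l.euler}, the support of the central fiber is equivalent to $Z$. The fiber and its support then have the same Hilbert polynomial, so they coincide. Thus $x\in X_3$, a contradiction.

The closed orbits $Z_1$ form a subset of codimension at least $2$ in $\sC|_{X_3}$, and $\tau$ is \'etale over $X_3$. So the tangent directions of a general member $\gamma$ all lie in the open orbits. The frames sending $z$ to $[\dot\gamma]$ therefore form a principal $H$-bundle on $\BP^1$. Let $t_{ik}$ be transition functions of $\sO(1)$. By Lemmas \ref{l.constant} and \ref{l.euler}(ii), this $H$-bundle has local sections whose transition functions act by $t_{ik}^2$ on $\C\alpha$ and by $t_{ik}^{-1}$ on $W$. Now (ii) follows from Lemma \ref{l.euler}(iii).

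In case (b), take $X^o=X_3$. In case (a), the Frobenius bracket induces a homomorphism $\sP(\fm_{-2})\to TX/D$ on $X_3$, which is an isomorphism over $X_2$. Let $X^o$ be the set where it is an isomorphism. By (ii) and Notation \ref{n.h}(i), the two bundles have degrees $3$ and $7-\tr(h|_V)=3$ on $\gamma$. So $\gamma$ lies in $X^o$.
\end{proof}

\begin{proposition}\label{p.vanish}
Let $X'\subset X^o$ be a Zariski open set containing the general members of $\sK$. Let $M$ be a $G_0$-module on which all eigenvalues of $E$ are nonnegative. Regard a section of $\sP(M)$ over $X'$ as an equivariant function $s:\sP|_{X'}\to M$. Then all values of $s$ are $F_0$-invariant. In particular, $s=0$ if all eigenvalues of $E$ are positive.
\end{proposition}

\begin{proof}
A general frame sends $z$ to a tangent direction of a general member $\gamma$. By Proposition \ref{p.extend}(ii), the quotient of $\gamma^*\sP(M)$ by the subbundle defined by $M_{(\ge0)}$ has no nonzero section. So $s$ takes values in $M_{(\ge0)}$ at general frames, hence at all frames. The span $M'$ of these values is a $G_0$-submodule contained in $M_{(\ge0)}$. By Notation \ref{n.h}(ii),
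$$0\le\tr(h|_{M'})=-\kappa\tr(E|_{M'})\le0.$$
Thus $h$ and $E$ act trivially on $M'$. The ideal that they generate in $\ff_0$ is all of $\ff_0$.
\end{proof}

\section{Obstructions to flatness}\label{s.gauge}

This section is a version of Tanaka's prolongation procedure \cite{Ta70}, close to \cite[Section 2]{HL21}. The theorem in \cite{HL21} assumes that the bundles of obstructions have no sections at all, which fails in our situation. We therefore give a direct argument that identifies the individual obstructions.

\begin{definition}\label{d.gauge}
Let $\fl_-$ be a negatively graded Lie algebra generated by $\fl_{-1}$. Let $L_0$ be a connected algebraic group of graded automorphisms of $\fl_-$, whose Lie algebra $\fl_0$ contains the grading element. Assume that the prolongation $\fl=\oplus\fl_k$ of $(\fl_-,\fl_0)$ is finite-dimensional, and put $\fl^k=\oplus_{j\ge k}\fl_j$. Let $L$ be the adjoint group of $\fl$. The subgroup $L^0=L_0\ltimes\exp\fl^1$ is closed, as $\fl^0$ is its own normalizer.
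\begin{itemize}
\item[(i)] Let $C^i_k$ be the part of degree $k$ of $\Hom(\wedge^i\fl_-,\fl)$, let $\p$ be the Lie algebra coboundary, and put $O_k=C^2_k/\p C^1_k$. By the definition of the prolongation, the kernel of $\p$ on $C^1_k$ is $\p\fl_k$ for all $k\ge1$.
\item[(ii)] An {\em $L_0$-structure} on a complex manifold $X$ consists of subbundles $T^{-1}\subset T^{-2}\subset\cdots$ exhausting $TX$ with $[T^i,T^j]\subset T^{i+j}$, and a principal $L_0$-bundle $\sQ$ of graded Lie algebra isomorphisms $\fl_-\to\gr T_xX$. The space $L/L^0$ has a natural $L$-invariant one.
\item[(iii)] An $\fl$-valued form has {\em order $\ge k$} if it maps $T^{j_1}\times\dots\times T^{j_i}$ into $\fl^{j_1+\dots+j_i+k}$. A {\em gauge} is a local $\fl$-valued 1-form $\theta$ of order $\ge0$ such that the induced map $\gr TX\to\fl_-$ is inverse to a section of $\sQ$, called its {\em frame}. In this frame, an $i$-form $\eta$ of order $\ge k$ has a leading term $\eta_k$, which is a function with values in $C^i_k$.
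\item[(iv)] A gauge is {\em $k$-flat} if $\Omega(\theta)=d\theta+\frac12[\theta,\theta]$ has order $\ge k$, and {\em flat} if $\Omega(\theta)=0$.
\end{itemize}
\end{definition}

Gauges exist locally. Every gauge is 1-flat, because its frame preserves brackets.

\begin{proposition}\label{p.gauge}
Suppose that $k$-flat gauges exist near every point of $X$, where $k\ge1$.
\begin{itemize}
\item[(i)] The classes of $\Omega(\theta)_k$ in $O_k$ define a global section $\omega_k$ of $\sQ(O_k)$.
\item[(ii)] If $\omega_k=0$, then $(k+1)$-flat gauges exist near every point.
\item[(iii)] If all the successive sections $\omega_1,\omega_2,\dots$ vanish, then flat gauges exist near every point, and any two of them differ locally by an $L^0$-valued gauge transformation. Each flat gauge is induced by a local isomorphism of $L_0$-structures from $X$ to $L/L^0$.
\end{itemize}
\end{proposition}

\begin{proof}
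Let $\theta$ be a gauge and let $\eta$ be a 1-form of order $\ge j\ge1$. Then $\theta+\eta$ is a gauge with the same frame, and
$$\Omega(\theta+\eta)-\Omega(\theta)=d\eta+[\theta,\eta]+\tfrac12[\eta,\eta].$$
Evaluate this on sections $\xi$ of $T^a$ and $\xi'$ of $T^b$. The terms $\xi(\eta(\xi'))$, $\xi'(\eta(\xi))$ and $[\eta(\xi),\eta(\xi')]$ lie in $\fl^{a+b+j+1}$. Hence the difference has order $\ge j$, and
\begin{equation}\label{e.change}
(\Omega(\theta+\eta)-\Omega(\theta))_j=\p\eta_j.
\end{equation}
For a function $g$ with values in $L^0$, the form $\theta^g={\rm Ad}(g^{-1})\theta+g^{-1}dg$ is a gauge, and $\Omega(\theta^g)={\rm Ad}(g^{-1})\Omega(\theta)$. If $g$ has values in $L_0$, the frame is multiplied by $g$, and the leading term of $\Omega$ changes equivariantly. If $g=\exp y$ with $y$ taking values in $\fl_j$, $j\geq 1$, then the frame and the leading term of $\Omega$ are unchanged. In this case $\theta^g-\theta$ has order $\ge j$ and leading term $\p y$.

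Let $\theta$ and $\theta'$ be $k$-flat. After an $L_0$-valued transformation they have the same frame, so $\eta=\theta'-\theta$ has order $\ge1$. Suppose that it has order $\ge j$ with $j<k$. Then $\p\eta_j=0$ by \eqref{e.change}, so $\eta_j=\p y$ for a function $y$ with values in $\fl_j$. Replacing $\theta$ by $\theta^{\exp y}$ raises the order of $\eta$. We may thus assume that $\eta$ has order $\ge k$, and \eqref{e.change} proves (i).

If $\omega_k=0$, choose $\eta$ locally of order $\geq k$ with $\p\eta_k=-\Omega(\theta)_k$. Then $\theta+\eta$ is $(k+1)$-flat, proving (ii).

For large $k$, all 1-forms and 2-forms of order $\ge k$ vanish. This gives the existence and uniqueness in (iii). A flat gauge is locally the pull-back of the Maurer--Cartan form by a map to $L$. The composition of this map with $L\to L/L^0$ is the required local isomorphism.
\end{proof}

\section{Local equivalence of VMRT-structures}\label{s.local}

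We keep the notation of Section \ref{s.curves}. The subspaces $\ff_{-1}\subset\fm_{-1}$ and $\ff_{-3}\subset\fm_{-2}$ are $G_0$-stable. On $X^o$, define subbundles
$$D^{-1}\subset D^{-2}=D\subset D^{-3}\subset D^{-4}=TX$$
by $D^{-1}=\sP(\ff_{-1})$ and $D^{-3}/D=\sP(\ff_{-3})$. In $\fm$ we have $[\ff_{-1},\ff_{-1}]=0$ and $[\ff_{-1},V]\subset\ff_{-3}$. Therefore $[D^i,D^j]\subset D^{i+j}$. Each frame in $\sP$ identifies the symbol algebra of this finer filtration with $\ff_-$, equipped with some graded Lie bracket $\{\,,\}$.

For $c\in\C$, let $[\,,]_c$ be the Lie bracket on $\ff_-$ obtained from that of $\ff$ by multiplying the brackets of two odd elements by $c$.

\begin{lemma}\label{l.c}
There is a regular function $c$ on $\sP$ with $\{\,,\}=[\,,]_c$. It is a section of the line bundle $\sP(\chi)$, where the character $\chi$ is trivial on $F_0\ltimes\exp\ff_1$ and $\chi(t^A)=t^{-2}$. If $c\not\equiv0$, then $c$ has no zero on a general member of $\sK$.
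\end{lemma}

\begin{proof}
By Proposition \ref{p.extend}(i), $\{\,,\}$ agrees with $[\,,]$ on $\ff_{-1}\times\ff_{-2}$ and on $\ff_{-2}\times\ff_{-2}$. Its restriction to $\wedge^2\ff_{-1}$ is a section of $\sP(M)$ for $M=\Hom(\wedge^2\ff_{-1},V/\ff_{-1})$. Since $E$ acts trivially on $M$, the values of this section are $F_0$-invariant by Proposition \ref{p.vanish}. The module $\ff_{-2}$ occurs exactly once in $\wedge^2\ff_{-1}$. So the restriction is $c\,[\,,]$ for a section $c$ of $\sP(\chi)$.

In case (a), the two brackets $\{\,,\}$ and $[\,,]_c$ could still differ on $\ff_{-1}\times\ff_{-3}$. Both satisfy the Jacobi identity, so their difference vanishes by Lemma \ref{l.symbol}(i). Finally, $\sP(\chi)$ is trivial on a general member by Proposition \ref{p.extend}(ii), which gives the last assertion.
\end{proof}

\begin{proposition}\label{p.nonzero}
If $c\not\equiv0$, then $\sC$ is locally equivalent to the VMRT-structure of $Y$ at a general point.
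\end{proposition}

\begin{proof}
The set $X'=\{c\ne0\}\subset X^o$ contains the general members of $\sK$. Since $(-1)^A=\exp(\pi iE)$ lies in $F_0$, the kernel of $\chi$ is $F_0\ltimes\exp\ff_1$. The frames with $c=1$ form a principal bundle $\sP'$ for this kernel. Then $\sQ=\sP'/\exp\ff_1$ is an $F_0$-structure for the filtration $D^\bullet$, with symbol algebra $\ff_-$.

Let $M$ be an $F_0$-module on which $E$ acts by an integer $k>0$. It extends to a $G_0$-module on which $\exp\ff_1$ acts trivially and $t^A$ acts by $t^k$. Then $\sQ(M)=\sP(M)|_{X'}$, and Proposition \ref{p.vanish} gives
\begin{equation}\label{e.vanish}
H^0(X',\sQ(M))=0.
\end{equation}
The prolongation of $(\ff_-,\ff_0)$ is $\ff$ by \cite[Theorems 5.2 and 5.3]{Ya93}, whose exceptions do not include our two gradations. We apply Proposition \ref{p.gauge} with $\fl=\ff$ and $L^0=P$. As $E$ acts on $O_k$ by $k$, all obstructions vanish by \eqref{e.vanish}. So there are flat gauges, induced by local isomorphisms from $X'$ to $Y$.

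It remains to compare the VMRT's. Let $\phi\in\sP'_x$, and choose a flat gauge whose frame at $x$ is the image of $\phi$ in $\sQ$. This gauge identifies $T_xX$ with $\ff/\fp$, and so gives an isomorphism $\phi':V\to D_x$. We have $\phi'=\phi\circ(1+b)$ for some $b\in\Hom(\ff_{-2},\ff_{-1})$. By Proposition \ref{p.gauge}(iii), the class of $b$ modulo $\ff_1$ depends only on the image of $\phi$ in $\sQ$. It defines a section of $\sQ(\Hom(\ff_{-2},\ff_{-1})/\ff_1)$. Here $E$ acts by $1$, so the section vanishes by \eqref{e.vanish}. Hence $\phi'(Z)=\phi(Z)=\sC_x$, and the local isomorphisms to $Y$ preserve the VMRT-structures.
\end{proof}

Let $G^0\subset G$ be the groups attached to $(\fm,G_0)$ by Definition \ref{d.gauge}. The point $o\in G/G^0$ and the cone $\w Z\subset\fm_{-1}$ determine a $G$-invariant subbundle of $\BP T(G/G^0)$. Its restriction to the open orbit of $\exp\fm$ through $o$ is locally the flat model.

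\begin{proposition}\label{p.zero}
If $c\equiv0$, then $\sC|_{X^o}$ is locally equivalent to the flat model.
\end{proposition}

\begin{proof}
We apply Proposition \ref{p.gauge} to the $G_0$-structure $\sP$ for the filtration $D\subset TX$, with $\fl=\fg$. By Proposition \ref{p.prolong}, the eigenvalues of $A$ are at least $-1$ on $C^1_k$ and at least $-2$ on $C^2_k$. Moreover, $E$ acts on $C^2_k$ as $2k+A$. For $k\ge2$, all eigenvalues of $E$ on $O_k$ are thus positive, and $\sP(O_k)$ has no nonzero section by Proposition \ref{p.vanish}.

For $k=1$, the same proposition shows that $\omega_1$ takes values in the kernel of $E$ on $O_1$. This kernel is the $(-2)$-eigenspace of $A$, which is
$$\Hom(\wedge^2\ff_{-1},\ff_{-2})\oplus\Hom(\ff_{-1}\otimes\ff_{-3},\ff_{-4}).$$
It suffices to show that these two components of $\Omega(\theta)_1$ vanish for any gauge $\theta$. We have
$$\Omega(\theta)(\xi,\xi')=\xi(\theta(\xi'))-\xi'(\theta(\xi))-\theta([\xi,\xi'])+[\theta(\xi),\theta(\xi')],$$
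with $\theta(D^{-1})\subset\ff_{-1}+\fg^0$ and $\theta(D^{-3})\subset\ff_{-3}+\fg^{-1}$. Since $c\equiv0$, Lemma \ref{l.c} gives $[D^{-1},D^{-1}]\subset D^{-1}$ and $[D^{-1},D^{-3}]\subset D^{-3}$.

If $\xi$ and $\xi'$ are sections of $D^{-1}$, all four terms lie in $\ff_{-1}+\fg^0$. If $\xi$ is a section of $D^{-1}$ and $\xi'$ is a section of $D^{-3}$, all four terms lie in $\ff_{-3}+\fg^{-1}$. For the last term, we use that $\ff_{-1}$ and $\ff_{-3}$ are $\fg_0$-stable and the brackets of $\fm$. Hence both components vanish and $\omega_1=0$.

So $\sP$ is locally isomorphic to the $G_0$-structure of $G/G^0$. As $\sP$ determines $\sC$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.local}]
Combine Propositions \ref{p.nonzero} and \ref{p.zero}.
\end{proof}

\section{Torus actions arising from the flat model}\label{s.flat}

In this section, $X$ is a Fano manifold of Picard number 1 as in Theorem \ref{t.local}. We assume that $\sC$ is equivalent to the flat model near a general point $x$, and derive a contradiction.

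Identify a neighborhood of $x$ with one of $o\in G/G^0$. By Theorem \ref{t.CF}, the elements of $G$ near the identity extend to automorphisms of $X$. These extensions vary holomorphically, because the linear algebraic group $\Aut(X)$ embeds as the orbit of a suitable finite tuple of points near $x$. So the local action of $\fg$ extends to $X$.

The homomorphism $\ff^{\ev}\to\fg$ now gives an action of $\Gamma={\rm Spin}_9$ on $X$. The element $A$ generates a $\C^*$-action commuting with $\Gamma$, since $\exp(2\pi iA)$ is the identity near $x$. The isotropy algebra of $\Gamma$ at $x$ is the parabolic subalgebra $\ff^{\ev}\cap\fp$, with Levi factor $\ff_0$. Hence $B=\Gamma\cdot x$ is projective and of positive dimension.

The group $\C^*$ fixes $B$ pointwise. It acts on $T_xX\cong\ff_-$ with weight $0$ on the even part, which is $T_xB$, and with weight $1$ on the odd part. So the normal bundle $N$ of $B$ has rank $8$ and weight $1$. Put $\Lambda=K_X^{-1}|_B$. Adding up the roots of $\ff_-$, we find that $\Lambda_x$ has weight $-\iota\varpi$, where
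$$\iota=7,\ \ \varpi=(1,1,1,0)\ \mbox{ in case (a)};\qquad\iota=11,\ \ \varpi=(1,0,0,0)\ \mbox{ in case (b)}.$$
Define $H_{k,j}=H^0(B,\Sym^jN^*\otimes\Lambda^{k})$.

Let $B'$ be the sink of the $\C^*$-action, namely, the fixed component at which all normal weights are negative \cite{BB73}. Let $-\delta$ be the sum of these weights. Then
\begin{equation}\label{e.delta}
\delta\ge\dim X-\dim B'\geq 1.
\end{equation}

\begin{lemma}\label{l.sink}
For large $k$, the largest $j$ with $H_{k,j}\ne0$ is $(8+\delta)k$, and
$$\dim H_{k,(8+\delta)k}\ge\dim H^0(B',K_X^{-k}|_{B'}).$$
\end{lemma}

\begin{proof}
By \cite{BB73}, the points whose limit as $t\to0$ lies in $B$ form a Zariski open set $X^+$. It is a locally trivial fibration over $B$, whose fibers are affine spaces on which $\C^*$ acts by scalars. The transition maps commute with scalars, so they are linear. Thus $X^+$ is the total space of $N$.

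The set $X\setminus X^+$ contains no divisor, since such a divisor would be ample and disjoint from $B$. Therefore
$$H^0(X,K_X^{-k})=H^0(X^+,K_X^{-k})=\oplus_{j\ge0}H_{k,j},$$
and $\C^*$ acts on $H_{k,j}$ with weight $8k-j$. The fibers of $K_X^{-k}$ over $B'$ have weight $-\delta k$. Taylor expansion at a point of $B'$ shows that all weights of $H^0(X,K_X^{-k})$ are at least $-\delta k$. For large $k$, restriction to $B'$ is surjective, and it kills every weight space except that of weight $-\delta k$.
\end{proof}

\begin{lemma}\label{l.sections}
We have $H_{k,j}=0$ for $j>2\iota k$. Moreover, $\dim H_{k,2\iota k}=O(k^{13})$ in case (a), and $\dim H_{k,2\iota k}=1$ in case (b).
\end{lemma}

\begin{proof}
Put $m=\iota k$. Let $\Gamma_x$ be the isotropy group. An irreducible $\Gamma$-module $M_\lambda$ has highest weight $\lambda$ with $\lambda_1\ge\lambda_2\ge\lambda_3\ge\lambda_4\ge0$, and lowest weight $-\lambda$. By Frobenius reciprocity, its multiplicity in $H_{k,j}$ is
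$$\dim\Hom_{\Gamma_x}(M_\lambda,\Sym^jN_x^*\otimes\Lambda_x^k).$$
The lowest weight vector generates $M_\lambda$ under $\Gamma_x$. So this number is at most the multiplicity of the irreducible $\ff_0$-module of highest weight $\lambda$ in $\Sym^jN_x\otimes\C_{m\varpi}$.

In case (b), all weights of $N_x$ have first coordinate $-\frac12$. So $\lambda_1=m-\frac j2$, and $j\le2m$. If $j=2m$, then $\lambda=0$. The invariants of ${\rm Spin}_7$ in $\Sym N_x^*$ are the polynomials in one quadratic form, and the unipotent radical of $\Gamma_x$ acts trivially on $N_x$. Hence $\dim H_{k,2m}=1$.

In case (a), the weights of $N_x$ are $-\frac12\varpi+\ep\pm\frac12\ep_4$ with $\ep\in\{0,\ep_1,\ep_2,\ep_3\}$. So, as a module over $\ff_0=\mathfrak{gl}_3\oplus\fsl_2$,
$$N_x=(\C\oplus\C^3)\otimes{\det}^{-1/2}\otimes\C^2.$$
Apply the Cauchy formula and the branching rule from $\mathfrak{gl}_4$ to $\mathfrak{gl}_3$. The highest weights of $\Sym^jN_x\otimes\C_{m\varpi}$ are
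$$\lambda=\Big(m-\tfrac j2+\nu_1,\ m-\tfrac j2+\nu_2,\ m-\tfrac j2,\ \tfrac{a_1-a_2}2\Big),$$
with one summand for each choice of integers
$$a_1\ge\nu_1\ge a_2\ge\nu_2\ge0,\qquad a_1+a_2=j.$$
The condition $\lambda_3\ge\lambda_4\ge0$ forces $j\le2m$. If $j=2m$, it forces $a_1=a_2=\nu_1=m$. Thus $H_{k,2m}$ embeds in the sum of the modules $M_{(m,\nu,0,0)}$ for $0\le\nu\le m$. Four of the sixteen positive roots of $\mathfrak{so}_9$ are orthogonal to $(m,\nu,0,0)$. By the Weyl dimension formula, each of these $m+1$ modules has dimension $O(m^{12})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.flat}]
In case (b), Lemmas \ref{l.sink} and \ref{l.sections} give $8+\delta=22$ and $\dim B'=0$. So $\delta=14$, while \eqref{e.delta} gives $\delta\ge15$. This is a contradiction.

In case (a), the two lemmas give $8+\delta\le14$. The line bundle $\det D^{-1}$ on $X^o$ extends to a line bundle $\mathcal L$ on $X$. By Proposition \ref{p.extend}(ii), its degree on a general member of $\sK$ is $\tr(h|_{\ff_{-1}})=1$. The degree of $K_X^{-1}$ is $p+2=7$, and ${\rm Pic}(X)\cong{\mathbb Z}$, so $K_X^{-1}\cong{\mathcal L}^7$.

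Lift the $\C^*$-action to $\mathcal L$. The difference $8+\delta$ between the weights of $K_X^{-1}$ over $B$ and over $B'$ is then $7$ times the corresponding difference for $\mathcal L$. Hence $8+\delta=14$ and $\delta=6$. The two lemmas now give $\dim B'\le13$. Then \eqref{e.delta} gives $\delta\ge20-13=7$, again a contradiction.
\end{proof}

\end{document}
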